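\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\ap[1]{\mathrm{AP}_{#1,\mathrm{cb}}^{\mathrm{Schur}}}
\newcommand\cox{\mathsf{h}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Ad{Ad}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thmA}{Theorem \ref{thm:suff}}
\newtheorem*{thmB}{Theorem \ref{thm:nec}}
\newtheorem*{thmC}{Theorem \ref{thm:main}}

\title[A Wiener test for approximation by Schur multipliers]{A Wiener test for approximation by Schur multipliers on $\SL(n,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lafforgue and de la Salle introduced the property $\ap{p}$ of a Lie group as a necessary condition for the noncommutative $L^p$-spaces of its lattices to have the operator space approximation property. For every $n\geq 3$, we characterize the critical exponent of this property for $\SL(n,\R)$ in Euclidean terms. Let $N_p(k)$ be the least completely bounded norm on $L^p(\R^{n-1})$ of a cutoff separating the $e^{-2k}$-neighbourhood of a piece of paraboloid from the complement of its $e^{-k}$-neighbourhood. If $\SL(n,\R)$ has the $\ap{p}$, then $\sum_i N_p(2^i)^{-1}$ diverges. If this series diverges, then $\SL(n,\R)$ has the $\ap{q}$ for all $2\leq q<p$. As a consequence, Schur approximation passes from some groups to groups of much larger rank, for instance from split $E_8$ to $\SL(30,\R)$.
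\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A countable group $\Gamma$ gives rise to a von Neumann algebra $L(\Gamma)$ with a trace $\tau$. Completing it for the norms $\tau(|x|^p)^{1/p}$ produces the noncommutative $L^p$-spaces $L^p(L(\Gamma))$. Such a space has the operator space approximation property (OAP) if its identity is a pointwise limit of finite-rank maps, the convergence persisting after tensoring with the compact operators. It has the stronger completely bounded approximation property (CBAP) if the maps can be chosen uniformly completely bounded.

For a lattice $\Gamma$ in a simple Lie group $G$, Lafforgue and de la Salle \cite{LdlS} showed that the OAP of $L^p(L(\Gamma))$ forces $G$ to have the property $\ap{p}$ of completely bounded approximation by Schur multipliers on $S^p$. This property is unchanged when $p$ is replaced by its conjugate exponent, and it gets stronger as $p\geq2$ increases. We therefore take $2\leq p<\infty$ throughout, and put
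\[
 p(G)=\sup\{p\geq 2 : G \text{ has the } \ap{p}\}.
\]
It was proved in \cite{LdlS} that $p(\SL(3,\R))\leq 4$. De Laat \cite{dL} obtained $p(G)\leq 12$ for all connected simple Lie groups with finite center and real rank at least two. De Laat and de la Salle \cite{dLdlS} showed that $p(\SL(n,\R))\to2$ as $n\to\infty$. In the positive direction, Lai and Liu \cite{LL} recently proved that $p(\SL(3,\R))=4$, by a fourth moment computation specific to that group.

Parcet noticed that the exponents in these results resemble those of the Bochner--Riesz problem (see \cite{P,dlS}). The first formal link is due to de la Salle \cite[Theorem 1.4]{dlS}. He showed that if the radial $S^p$-multipliers on the $m$-dimensional sphere share a modulus of continuity that is integrable against $\frac{d\delta}{\delta|\log\delta|}$, then $L^p(L(\SL(2m-1,\mathbb{Z})))$ fails the OAP. He deduced that the OAP for some $p\neq2$ implies a form of the Kakeya conjecture. This leaves the question whether Euclidean harmonic analysis is merely one source of obstructions, or whether it accounts for all of them. We show that for the $\ap{p}$ on $\SL(n,\R)$ it accounts for all of them, up to the endpoint, and that the relevant dimension is $n-1$.

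Let $d\geq1$. For a bounded function $f$ on $\R$, let $\|f\|_{p,d}$ be the norm on $S^p$ of the Schur multiplier with symbol
\[
 f(s+t+\langle x,y\rangle),\qquad (x,s),(y,t)\in[-1,1]^d\times\R .
\]
For continuous $f$ this is, up to constants, the completely bounded norm on $L^p(\R^{d+1})$ of the Fourier multiplier $f(\tau-\frac12|\xi|^2)$, localized to bounded $\xi$ (Remark \ref{rmk:fourier}). For $k\geq 1$, put
\[
 N_{p,d}(k)=\inf\big\{\|f\|_{p,d} : f\in C(\R),\ f(z)=1 \text{ if } |z|\leq e^{-2k},\ f(z)=0\text{ if } |z|\geq e^{-k}\big\}.
\]
We consider the following condition, which has the form of Wiener's test in potential theory:
\[
 (W_{p,d})\qquad\qquad \sum_{i=0}^\infty\frac{1}{N_{p,d}(2^i)}=\infty .
\]
Our results are as follows.

\begin{thmA}
Let $n\geq3$. If $(W_{p,n-2})$ holds, then $\SL(n,\R)$ has the $\ap{q}$, with constant $1$, for all $q\in[2,p)$.
\end{thmA}

\begin{thmB}
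Let $G$ be a connected split simple Lie group with finite center, of type $A$, $D$ or $E$, with Coxeter number $\cox\geq3$. If $G$ has the $\ap{p}$, then $(W_{p,\cox-2})$ holds.
\end{thmB}

\begin{thmC}
For every $n\geq 3$,
\[
p(\SL(n,\R))=\sup\{p\geq2:(W_{p,n-2})\text{ holds}\}.
\]
For $G$ as in Theorem \ref{thm:nec}, we have $p(G)\leq p(\SL(\cox,\R))$. If $\Gamma$ is a lattice in $G$ and $(W_{p,\cox-2})$ fails, then $L^p(L(\Gamma))$ has neither the OAP nor the CBAP.
\end{thmC}

For example, $p(E_{8(8)})\leq p(\SL(30,\R))$, although the first group has rank $8$ and the second has rank $29$. Theorem \ref{thm:suff} does not require the Euclidean norms to be bounded. A loss of $\log\log\frac1\delta$ at thickness $\delta$ is allowed.

These results reduce the computation of $p(\SL(n,\R))$ to a Euclidean problem, but they do not complete it. We do not decide $(W_{p,d})$ when $d\geq2$ and $2<p\leq 2+\frac2d$. Also, Theorem \ref{thm:suff} gives the $\ap{q}$, and we do not know whether the OAP of $L^q(L(\Gamma))$ follows.

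Theorem \ref{thm:nec} is proved by Lafforgue's method of zigzag paths in a Weyl chamber \cite{L}, as in \cite{LdlS,dL,dlS}. Heisenberg subgroups, which appear in the non-Archimedean arguments of \cite{L,LdlS}, replace compact Gelfand pairs. In the proof of Theorem \ref{thm:suff}, we take from \cite{LL} the use of logarithmically averaged cutoffs of matrix entries and their localization to balls. The main new step is the summation over scales. Up to small uniform errors, cutoffs at widely separated scales act on distinct differences of a random matrix martingale, and the noncommutative Burkholder inequality bounds their sum by the largest term. This resembles theorems of Carbery and Seeger on sums of dyadic Fourier multipliers. Martingales of block diagonal matrices were used for radial multipliers on trees in \cite{GPPW}.

Section \ref{sec:prelim} collects background and two lemmas on multipliers of the paraboloid. Theorem \ref{thm:suff} is proved in Section \ref{sec:sl}, and Theorems \ref{thm:nec} and \ref{thm:main} in Section \ref{sec:nec}.

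\section{Preliminaries}\label{sec:prelim}
Constants $C$ may depend on the group, on $p$, $q$, $d$, and on auxiliary functions fixed once and for all. They never depend on the scale $k$.

\subsection{Schur multipliers on Schatten classes}
A symbol is a bounded function $\Theta:I\times J\to\C$. We write $\|\Theta\|_p$ for the supremum of the norms of the maps $(A_{ab})\mapsto(\Theta(i_a,j_b)A_{ab})$ on $S^p$, over all finite families $(i_a)$ in $I$ and $(j_b)$ in $J$. Repetitions are allowed, so this is a completely bounded norm. The following facts are standard (see \cite[Section 1]{LdlS}).

\begin{lem}\label{lem:calc}
\begin{enumerate}
\item We have $\sup|\Theta|=\|\Theta\|_2\leq\|\Theta\|_p$. If $\frac1q=\frac\theta p+\frac{1-\theta}2$ with $\theta\in[0,1]$, then $\|\Theta\|_q\leq\|\Theta\|_p^\theta(\sup|\Theta|)^{1-\theta}$.
\item The norm is submultiplicative. It does not increase if $\Theta$ is composed with maps $I'\to I$ and $J'\to J$. A symbol $a(i)b(j)$ has norm $\sup|a|\sup|b|$. In particular, $\|\Theta\|_p\leq|I|\sup|\Theta|$.
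\item If $\Theta$ is supported on rectangles $I_\nu\times J_\nu$, with the $I_\nu$ disjoint and the $J_\nu$ disjoint, then $\|\Theta\|_p=\sup_\nu\|\Theta|_{I_\nu\times J_\nu}\|_p$.
\end{enumerate}
\end{lem}

\subsection{The property $\ap{p}$}\label{sec:ap}
For a function $\varphi$ on $G$, put $\check\varphi(g,g')=\varphi(g^{-1}g')$. If $\varphi$ is bounded and continuous, then $\|\check\varphi\|_p$ is the completely bounded norm of the corresponding multiplier on $S^p(L^2(G))$ \cite[Theorem 1.19]{LdlS}. The group $G$ has the $\ap{p}$ if some net $\varphi_\iota$ in the Fourier algebra $A(G)$ tends to $1$ uniformly on compact sets and has $\|\check\varphi_\iota\|_p$ bounded. The constant of the property is the infimum of the possible bounds. For a Lie group we have $C_c^\infty(G)\subset A(G)\subset C_0(G)$.

Among connected simple Lie groups with finite center, the property is invariant under local isomorphism \cite[Section 2.6]{dL}. If $\Gamma$ is a lattice in $G$ and $L^p(L(\Gamma))$ has the OAP, then $G$ has the $\ap{p}$ \cite[Theorem 2.5 and Corollary 3.13]{LdlS}.

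\subsection{The noncommutative Burkholder inequality}
Let $E_0,\dots,E_J$ be the trace preserving conditional expectations onto an increasing sequence of unital $*$-subalgebras of a matrix algebra. Let $d_1,\dots,d_J$ satisfy $E_jd_j=d_j$ and $E_{j-1}d_j=0$. Junge and Xu \cite{JX} proved that $\|\sum_j d_j\|_{S^p}$ is equivalent, with constants depending only on $p\in[2,\infty)$, to
\begin{equation}\label{eq:burk}
 \Big(\sum_j\|d_j\|_{S^p}^p\Big)^{\frac1p}+\Big\|\sum_jE_{j-1}(d_j^*d_j)\Big\|_{S^{p/2}}^{\frac12}+\Big\|\sum_jE_{j-1}(d_jd_j^*)\Big\|_{S^{p/2}}^{\frac12}.
\end{equation}

\subsection{Partitions of $\SL(n,\R)$}
Put $\ell(g)=\log\max(\|g\|,\|g^{-1}\|)$ and $\dist(g,g')=\ell(g^{-1}g')$. Note that $\ell(g)\leq(n-1)\log\|g\|$. The pseudometric $\dist$ is bi-Lipschitz equivalent to the Riemannian distance on $\SL(n,\R)/\SO(n)$. Lang and Schlichenmaier \cite[Sections 2 and 3]{LS} proved that homogeneous Hadamard manifolds have finite Nagata dimension. For our space this means the following.

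\begin{lem}\label{lem:nagata}
There are constants $c_0$ and $m_0$ such that, for every $r>0$, the group $\SL(n,\R)$ has a partition into sets of diameter at most $c_0r$, coloured with $m_0$ colours, in which distinct sets of the same colour are at distance greater than $2r$.
\end{lem}

We also use a well-known consequence.

\begin{lem}\label{lem:random}
For every $r>0$ there is a random partition of $\SL(n,\R)$ into sets of diameter at most $(c_0+1)r$ that separates any given $g,g'$ with probability at most $2m_0\dist(g,g')/r$.
\end{lem}

\begin{proof}
Order the colours and choose $t$ uniformly in $[0,\frac r2]$. Assign each point to the set of smallest colour within distance $t$ of it. Suppose that $g,g'$ are separated and $\dist(g,g')\leq r$. Then they are assigned different colours, so for some colour, $t$ lies between their distances to the union of the sets of that colour.
\end{proof}

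\subsection{Multipliers of the paraboloid}
Let $\Omega=[-1,1]^d\times\R$, and define $\sigma$ on $\Omega\times\Omega$ by
\[
\sigma((x,s),(y,t))=s+t+\langle x,y\rangle,
\]
so that $\|f\|_{p,d}=\|f\circ\sigma\|_p$. Replacing $(x,s,t)$ by $(ux,us+z,ut)$ shows that
\begin{equation}\label{eq:affine}
 \|f(u\,\cdot+z)\|_{p,d}\leq\|f\|_{p,d}\qquad(|u|\leq1,\ z\in\R).
\end{equation}
Multiply $x\mapsto e^{i\tau\langle x,y\rangle}$ by a fixed bump function and expand it in a Fourier series. The coefficient of index $m\in\mathbb{Z}^d$ is at most $C(1+|\tau|)^{d+1}(1+|m|)^{-d-1}$, uniformly in $y$. Hence $\|e^{i\tau\sigma}\|_p\leq C(1+|\tau|)^{d+1}$, and Fourier inversion gives
\begin{equation}\label{eq:smooth}
 \|f\|_{p,d}\leq C\max_{l\leq d+3}\sup|f^{(l)}|\qquad\text{for smooth $f$ supported in }[-1,1].
\end{equation}
In particular, $1\leq N_{p,d}(k)<\infty$.

\begin{rmk}\label{rmk:fourier}
Let $\beta\in C_c^\infty(\R^d)$ equal $1$ on $[-2,2]^d$, and let $f$ be bounded and continuous. By transference \cite{CdlS}, the completely bounded norm of the Fourier multiplier $\beta(\xi)f(\tau-\frac12|\xi|^2)$ on $L^p(\R^{d+1})$ equals the norm of the symbol $\beta(x-y)f(s-t-\frac12|x-y|^2)$. On a pair of unit cubes, $-\frac12|x-y|^2$ differs from the inner product of the recentred variables by a function of $x$ plus a function of $y$. These can be absorbed in $s$ and $t$. By Lemma \ref{lem:calc}, the norm is therefore comparable to $\|f\|_{p,d}$.
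\end{rmk}

The first lemma says that uniform errors that are small enough do not matter.

\begin{lem}\label{lem:robust}
Let $A=3(d+1)(d+4)$, $k\geq1$ and $B>0$. Let $h$ be a smooth function supported in $[-1,1]$ with $|h^{(l)}|\leq Be^{3kl}$ for $l\leq d+4$. If $\Theta$ is a symbol on $\Omega\times\Omega$ with $|h\circ\sigma-\Theta|\leq Be^{-Ak}$, then $\|h\|_{p,d}\leq C(\|\Theta\|_p+B)$.
\end{lem}

\begin{proof}
If $s\in[j,j+1)$ and $h\circ\sigma\neq0$, then $t\in[-j-d-2,-j+d+1]$. Split the integers $j$ into classes modulo $2d+4$, and use Lemma \ref{lem:calc}(3) and the invariance under $(s,t)\mapsto(s-j,t+j)$. This reduces the problem to the rows with $s\in[0,1)$.

Let $\eps=e^{-3k(d+4)}$. For a row $\omega=(x,s)$, let $\bar\omega=(\bar x,\bar s)$ be obtained by rounding all coordinates towards $0$ to multiples of $\eps$. There are at most $C\eps^{-d-1}=Ce^{Ak}$ rounded rows. So the symbol $h(\sigma(\bar\omega,\omega'))$ has norm at most $\|\Theta\|_p+CB$. For a column $\omega'=(y,t)$,
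\[
 h(\sigma(\omega,\omega'))-h(\sigma(\bar\omega,\omega'))=\big(s-\bar s+\langle x-\bar x,y\rangle\big)\int_0^1h'\big(\sigma(u\omega+(1-u)\bar\omega,\omega')\big)\,du .
\]
The first factor has norm at most $(d+1)\eps$. The second has norm at most $CB/\eps$ by \eqref{eq:smooth}.
\end{proof}

The second lemma turns the variation of a multiplier between two scales into an exact cutoff. Given $\eta\in(0,\frac14]$, fix an integer $L\geq A/\eta$ and a real function $\rho\in C_c^\infty(\frac12,1)$ with $\int\rho=1$ and $\int u^l\rho(u)\,du=0$ for $1\leq l<L$. Put $\rho_a(z)=e^a\rho(e^az)$. For a bounded even Borel function $f$, put
\[
 Df(z)=\int f(uz)\rho(u)\,du,\qquad f_{a,b}=D\big((Df)*(\rho_b-\rho_a)\big).
\]
Explicitly,
\begin{align}
 f_{a,b}(z)&=\iiint f(u'(uz-z'))\,\rho(u)\rho(u')(\rho_b-\rho_a)(z')\,du\,du'\,dz',\label{eq:fab}\\
 f_{a,b}(0)&=\iint\big(f(e^{-b}uu')-f(e^{-a}uu')\big)\rho(u)\rho(u')\,du\,du'.\label{eq:fab0}
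\end{align}

\begin{lem}\label{lem:step}
Let $k$ be sufficiently large, $\gamma=\eta k$, $\gamma\leq a\leq b\leq2k$ and $|f|\leq B$. There is a smooth function $h$ with the following properties.
\begin{enumerate}
\item We have $h(z)=f_{a,b}(0)$ if $|z|\leq e^{-b-\gamma}$, and $h(z)=0$ if $|z|\geq e^{-a+\gamma}$. Moreover, $\sup|h|\leq\sup|f_{a,b}|$.
\item If $|f_{a,b}\circ\sigma-\Theta|\leq Be^{-Ak}$, then $\|h\|_{p,d}\leq C(\|\Theta\|_p+B)$.
\end{enumerate}
\end{lem}

\begin{proof}
A change of variables gives $|(Df)^{(L)}(z)|\leq CB|z|^{-L}$. By Taylor's formula and the vanishing moments, both $(Df)*\rho_a$ and $(Df)*\rho_b$ differ from $Df$ by at most $CB(e^a|z|)^{-L}$ when $|z|\geq2e^{-a}$. Hence
\[
 |f_{a,b}(z)|\leq CB(e^a|z|)^{-L}\qquad(|z|\geq4e^{-a}).
\]
The $l$-th derivative of $(Df)*(\rho_b-\rho_a)$ is bounded by $C_lBe^{bl}$, and so is that of $f_{a,b}$. Since $D$ fixes constants and annihilates $z,\dots,z^{L-1}$,
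\[
 |f_{a,b}(z)-f_{a,b}(0)|\leq CB(e^b|z|)^L .
\]
Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
 h(z)=\zeta(2e^{a-\gamma}z)\Big(f_{a,b}(z)+\zeta(e^{b+\gamma}z)\big(f_{a,b}(0)-f_{a,b}(z)\big)\Big).
\]
Then (1) holds. The two estimates give $|h-f_{a,b}|\leq CBe^{-L\gamma}\leq CBe^{-Ak}$. Since $b+\gamma\leq3k$, we have $|h^{(l)}|\leq C_lBe^{3kl}$. Now (2) follows from Lemma \ref{lem:robust}.
\end{proof}

\section{The group $\SL(n,\R)$}\label{sec:sl}
Throughout this section, $G=\SL(n,\R)$, $d=n-2$ and $N(k)=N_{p,d}(k)$.

\begin{thm}\label{thm:suff}
Let $n\geq3$. If $(W_{p,n-2})$ holds, then $\SL(n,\R)$ has the $\ap{q}$, with constant $1$, for all $q\in[2,p)$.
\end{thm}

At each scale we construct two approximations of the same slowly varying function. The first is invariant, and its norm is polynomial in $N(k)$. The second is not invariant, but its norm is linear in $N(k)$.

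\begin{prp}\label{prp:scale}
Let $k$ be sufficiently large, and suppose that $N(k)\leq\sqrt k$. There are a function $\psi$ on $G$, a function $\varphi\in C_c^\infty(G)$ and a symbol $\Psi$ on $G\times G$ such that:
\begin{enumerate}
\item $\psi(1)=1$, $|\psi|\leq2$, $\psi(g)=0$ if $\ell(g)\geq k$, and $\check\psi$ is $\frac Ck$-Lipschitz in each variable;
\item $|\check\varphi-\check\psi|\leq\frac Ck$ and $|\Psi-\check\psi|\leq\frac Ck$;
\item $\|\check\varphi\|_p\leq CN(k)^{n^2+1}$ and $\|\Psi\|_p\leq CN(k)$.
\end{enumerate}
\end{prp}

For the proof, put $\eta=(30n(c_0+1))^{-1}$ and $\gamma=\eta k$. Let $w(r)=\gamma^{-1}w_0(r/\gamma)$, where $w_0$ is a fixed smooth probability density supported in $[0,1]$. In the next two lemmas, $k$ is as in the proposition.

\begin{lem}\label{lem:narrow}
There are $c\in[k,3k]$ and a smooth even function $h$ with $|h|\leq2$ and $\|h\|_{p,d}\leq CN(k)$, such that $h(z)=1$ for $|z|\leq e^{-c}$ and $h(z)=0$ for $|z|\geq e^{-c+3\gamma}$.
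\end{lem}

\begin{proof}
Take $f_0$ as in the definition of $N(k)$, with $\|f_0\|_{p,d}\leq2N(k)$. By \eqref{eq:affine} we may assume that $f_0$ is even, and $f(z)=\int f_0(e^{-r}z)w(r)\,dr$ satisfies the same bound. The function $P(j)=f(e^{-j})$ vanishes for $j\leq k-\gamma$ and equals $1$ for $j\geq2k$. Its Lipschitz constant is at most $CN(k)/k\leq Ck^{-1/2}$.

Choose $a\leq b$ in $[k-\gamma,2k]$, with $b-a\leq\gamma$, so that $\Delta=|P(b)-P(a)|$ is maximal. This interval is a union of at most $2/\eta$ intervals of length at most $\gamma$, so $\Delta\geq\eta/2$. Uniformly in $z$ and $a$,
\[
 \int\big|\log|z-z'|-\log\max(|z|,e^{-a})\big|\,|\rho_a(z')|\,dz'\leq C .
\]
Together with the Lipschitz bound, this gives
\[
 f_{a,b}(\pm e^{-j})=P(\min(j,b))-P(\min(j,a))+O(k^{-1/2})\qquad(j\in\R).
\]
Hence $|f_{a,b}(0)|\geq\Delta-Ck^{-1/2}$. By the maximality of $\Delta$, we also have $\sup|f_{a,b}|\leq\Delta+Ck^{-1/2}$.

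By \eqref{eq:affine} and \eqref{eq:fab}, $\|f_{a,b}\|_{p,d}\leq CN(k)$. Apply Lemma \ref{lem:step} with $\Theta=f_{a,b}\circ\sigma$ and $B=2N(k)$. Divide the resulting function by $f_{a,b}(0)$ and take its even part. This proves the lemma with $c=b+\gamma$.
\end{proof}

With $h$ and $c$ as in Lemma \ref{lem:narrow}, define
\[
 \chi(z)=\int h(e^{-c-r}z)w(r)\,dr,\qquad\chi_1(z)=\chi(e^{-5\gamma}z).
\]
The function $\chi$ is smooth, even and bounded by $2$. It equals $1$ on $[-1,1]$ and vanishes for $|z|\geq e^{4\gamma}$. It is $\frac Ck$-Lipschitz as a function of $\log|z|$.

\begin{lem}\label{lem:entry}
On the set of vectors $u,v\in\R^n$ with norms in $[e^{-k/3},e^{k/3}]$, the symbols $\chi(\langle u,v\rangle)$ and $\chi_1(\langle u,v\rangle)$ have norm at most $CN(k)$.
\end{lem}

\begin{proof}
For any two unit vectors $u,v$, there is an orthonormal basis in which $u_1\neq0$ and $v_n\neq0$. By compactness, there are $c_1>0$ and a finite partition of the sphere such that, for each ordered pair of pieces, a single basis gives $|u_1|\geq c_1|u|$ and $|v_n|\geq c_1|v|$ for all vectors with directions in those pieces. It suffices to treat one pair. Put
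\[
 x=\Big(\frac{c_1u_l}{u_1}\Big)_{1<l<n},\quad y=\Big(\frac{c_1v_l}{v_n}\Big)_{1<l<n},\quad s=\frac{c_1^2u_n}{u_1},\quad t=\frac{c_1^2v_1}{v_n}.
\]
Then $(x,s),(y,t)\in\Omega$ and $|\langle u,v\rangle|=e^{\alpha+\beta}|\sigma|$, where $\alpha=\log(|u_1|/c_1)$ and $\beta=\log(|v_n|/c_1)$. For large $k$ we have $|\alpha+\beta|\leq k\leq c$, so
\[
 \chi(\langle u,v\rangle)=\int_0^{7k}h(e^{-r}\sigma)\,w(r-c+\alpha+\beta)\,dr .
\]
The first factor has norm at most $CN(k)$ by \eqref{eq:affine}. The second has norm at most $C/k$ by Fourier inversion, because $\alpha$ depends only on $u$ and $\beta$ only on $v$. For $\chi_1$, replace $c$ by $c+5\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:scale}]
Integrating over the unit sphere with its invariant probability measure, put
\[
 \psi(g)=\chi(\|g\|),\qquad m(g)=\iint\chi(\langle gv,v'\rangle)\,dv\,dv',\qquad\varphi(g)=m(g)\prod_{i,j=1}^n\chi_1(g_{ij}).
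\]
Let $r=10n\gamma$, so that $(c_0+1)r=k/3$. Both $\psi$ and $\varphi$ vanish where $\ell>r$, and $\varphi$ is smooth. Assertion (1) follows from the properties of $\chi$.

There is a unit vector $e$ with $|gv|\geq\|g\||\langle v,e\rangle|$ for all $v$. Since $\log|\langle v,e\rangle|$ is integrable on the sphere,
\[
 \iint\big|\log|\langle gv,v'\rangle|-\log\|g\|\big|\,dv\,dv'\leq C .
\]
Hence $|m-\psi|\leq C/k$. If $\|g\|\leq e^{5\gamma}$, then $\varphi(g)=m(g)$. Otherwise $\psi(g)=0$ and $|\varphi(g)|\leq2^{n^2}|m(g)|\leq C/k$. This proves (2) for $\varphi$.

Take the partition of Lemma \ref{lem:nagata} at scale $r$. Let $\Lambda(g,g')$ be $1$ if $g'$ is within distance $r$ of the set containing $g$, and $0$ otherwise. Put $\Psi=\Lambda\check m$. Where $\Lambda$ vanishes, so do $\check\psi$ and $\check\varphi$. This proves (2) for $\Psi$, and it shows that $\check\varphi=\Lambda\check\varphi$.

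For each colour, $\Lambda$ is the indicator of rectangles with disjoint rows and disjoint columns. A left translation moves each rectangle into $\{\ell\leq k/3\}^2$, without changing $\check m$ or $\check\varphi$. On that set, Lemma \ref{lem:entry} applies to $\langle g^{-1}g'v,v'\rangle=\langle(g^{-1})^tv',g'v\rangle$ for all unit vectors $v,v'$. So $\check m$ and each of the $n^2$ other factors of $\check\varphi$ have norm at most $CN(k)$ there. Lemma \ref{lem:calc} now gives (3).
\end{proof}

The next lemma allows us to add many scales at the cost of one.

\begin{lem}\label{lem:mart}
Let $\mathcal P_0,\dots,\mathcal P_J$ be partitions of a finite set $I$, each refining the next. Let $E_j(x,y)$ be $1$ if $x,y$ lie in the same block of $\mathcal P_j$, and $0$ otherwise. Let $\Theta_j$ be a symbol that is constant on $U\times V$ for all $U,V\in\mathcal P_{j-1}$. Then
\[
 \Big\|\sum_{j=1}^J\Theta_j(E_j-E_{j-1})\Big\|_p\leq C\max_j\|\Theta_j\|_p ,
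\]
where $C$ depends only on $p$.
\end{lem}

\begin{proof}
The hypotheses persist when points of $I$ are repeated, so it suffices to test on a scalar matrix $T$ indexed by $I\times I$. Schur multiplication by $E_j$ is the conditional expectation onto the $\mathcal P_j$-block diagonal matrices, and we denote it by $E_j$ as well. Let $d_j=(E_j-E_{j-1})T$, and let $d_j'$ be the entrywise product of $\Theta_j$ and $d_j$. Both are martingale difference sequences.

Put $M=\max_j\|\Theta_j\|_p$. Then $\|d'_j\|_{S^p}\leq M\|d_j\|_{S^p}$. For $V\in\mathcal P_{j-1}$, the $V\times V$ block of $d_j'^*d_j'$ is
\[
 \sum_{U\in\mathcal P_{j-1}}|\Theta_j(U,V)|^2\,\big((d_j)_{U,V}\big)^*(d_j)_{U,V}.
\]
Hence $E_{j-1}(d_j'^*d_j')\leq M^2E_{j-1}(d_j^*d_j)$, and likewise for the products in the other order. Using \eqref{eq:burk} in both directions, we get $\|\sum d'_j\|_{S^p}\leq CM\|\sum d_j\|_{S^p}\leq2CM\|T\|_{S^p}$.
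\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:suff}]
Write $\frac1q=\frac\theta p+\frac{1-\theta}2$, and fix $\theta'\in(\theta,1)$. There are arbitrarily large $M$ such that $N(2^i)\leq M$ for at least $M^{\theta'}$ indices $i$. Indeed, otherwise, grouping the terms by size, the series in $(W_{p,d})$ would be bounded by $C\sum_l2^{l(\theta'-1)}<\infty$.

Take such an $M$, and put $\eps=e^{-(\log M)^2}$. Among these powers of two we can select $k_1,\dots,k_J$ with
\[
 k_1\geq\eps^{-2},\qquad k_{j+1}\geq\eps^{-2}k_j,\qquad J\geq\frac{M^{\theta'}}{C(\log M)^2}.
\]
For large $M$, Proposition \ref{prp:scale} applies to each $k_j$ and gives $\psi_j$, $\varphi_j$ and $\Psi_j$. Put
\[
 \varphi^{M}=\frac1J\sum_{j=1}^J\varphi_j\in C_c^\infty(G).
\]
We have $|\varphi^M(g)-1|\leq C(1+\ell(g))/k_1$, so $\varphi^M\to1$ uniformly on compact sets. It remains to estimate $\|\check\varphi^M\|_q$. We fix a finite subset $I$ of $G$ and restrict all symbols to $I\times I$.

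We construct random nested partitions of $I$. Let $\mathcal P_0$ consist of singletons. Given $\mathcal P_{j-1}$, let $\pi_{j-1}$ send each point to a chosen representative of its block. Take an independent partition as in Lemma \ref{lem:random}, at scale $k_j/\eps$. Put $x,y$ in the same block of $\mathcal P_j$ if this partition does not separate $\pi_{j-1}x$ and $\pi_{j-1}y$. By induction, the blocks of $\mathcal P_j$ have diameter at most $2(c_0+1)k_j/\eps$. Therefore:
\begin{itemize}
\item the blocks of $\mathcal P_{j-1}$ have diameter at most $C\eps k_j$;
\item two points at distance at most $k_j$ are separated by $\mathcal P_j$ with probability at most $C\eps$.
\end{itemize}
With $E_j$ as in Lemma \ref{lem:mart}, put
\[
 R_j(x,y)=\Psi_j(\pi_{j-1}x,\pi_{j-1}y)\,(E_j-E_{j-1})(x,y),\qquad Q_j=\check\varphi_j-\mathbb E(E_{j-1}+R_j),
\]
where $\mathbb E$ is the expectation over the partitions.

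We claim that $|Q_j|\leq C\eps$. If $E_j(x,y)=1$, then $(E_{j-1}+R_j)(x,y)$ equals either $1$, when $E_{j-1}(x,y)=1$, or $\Psi_j(\pi_{j-1}x,\pi_{j-1}y)$. In both cases it is within $C\eps$ of $\check\psi_j(x,y)$, by the first item and Proposition \ref{prp:scale}. If $E_j(x,y)=0$, then $(E_{j-1}+R_j)(x,y)=0$. By the second item, this event has probability at most $C\eps$ unless $\check\psi_j(x,y)=0$. Since $|\check\varphi_j-\check\psi_j|\leq C\eps$, the claim follows.

Also, $\|Q_j\|_p\leq CM^{n^2+1}$. By interpolation, $\|Q_j\|_q\leq C\eps^{1-\theta}M^{n^2+1}$.

Next, $\|\sum_jR_j\|_p\leq CM$ by Lemma \ref{lem:mart}. The $R_j$ are uniformly bounded and have disjoint supports, so $|\sum_jR_j|\leq C$. Hence $\|\sum_jR_j\|_q\leq CM^\theta$. Since $\|E_{j-1}\|_q\leq1$ and all constants are independent of $I$, we obtain
\[
 \|\check\varphi^M\|_q\leq1+\frac{CM^\theta}J+C\eps^{1-\theta}M^{n^2+1}.
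\]
The right-hand side tends to $1$ as $M\to\infty$.
\end{proof}

\section{Split groups and noncommutative $L^p$-spaces without the OAP}\label{sec:nec}

\begin{thm}\label{thm:nec}
Let $G$ be a connected split simple Lie group with finite center, of type $A$, $D$ or $E$, with Coxeter number $\cox\geq3$. If $G$ has the $\ap{p}$, then $(W_{p,\cox-2})$ holds.
\end{thm}

By Section \ref{sec:ap}, we may assume that $G$ is linear. Put $d=\cox-2$ and $N(k)=N_{p,d}(k)$. Fix a maximal compact subgroup $K$, a Cartan subspace $\mathfrak a$ and a system of positive roots. For a simple root $\alpha$, let $H_\alpha\in\mathfrak a$ be its coroot. Let $\iota_\alpha:\SL(2,\R)\to G$ be the associated homomorphism, chosen so that it maps $\SO(2)$ into $K$. For $\lambda\in\mathfrak a$, let $\delta(\lambda)$ be the minimum of $\alpha(\lambda)$ over the simple roots.

Let $\rho$ be the function of Lemma \ref{lem:step} for $\eta=\frac14$. Let $\kappa$ be the image of $\rho(u)\rho(u')\,du\,du'$ under $(u,u')\mapsto\log(uu')$. It is a signed measure on $[-2,0]$ of total mass $1$.

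Fix a $K$-bi-invariant probability density $\nu\in C_c^\infty(G)$. Given $\varphi_0\in C_0(G)$ with $\|\check\varphi_0\|_p\leq1$, put $\varphi=\nu*\varphi_0*\nu$. Then $\varphi\in C_0(G)$ is $K$-bi-invariant, $\|\check\varphi\|_p\leq1$, and
\begin{equation}\label{eq:lip}
 |\varphi(\exp(X)g)-\varphi(g)|+|\varphi(g\exp(X))-\varphi(g)|\leq C|X|\qquad(g\in G,\ X\in\mathfrak g).
\end{equation}
With $\alpha$ running over the simple roots, define
\[
 \Phi(\lambda)=\int\varphi\Big(\exp\Big(\lambda+\sum_\alpha t_\alpha H_\alpha\Big)\Big)\prod_\alpha d\kappa(t_\alpha).
\]
The theorem will follow from the next estimate.

\begin{prp}\label{prp:move}
There are constants $C$, $C_1$ and $k_0$, independent of $\varphi_0$, such that for all $k\geq k_0$, all $\mu\in\mathfrak a$ with $\delta(\mu)\geq C_1k$, and all simple roots $\alpha$,
\[
 |\Phi(\mu+tH_\alpha)-\Phi(\mu)|\leq\frac C{N(k)}\qquad(0\leq t\leq k/2).
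\]
\end{prp}

The following lemma realizes the $d$-dimensional paraboloid in the direction of every simple root.

\begin{lem}\label{lem:heis}
Let $\alpha$ be a simple root, let $\delta(\lambda)\geq0$, and put $f(z)=\varphi(\exp(\lambda+\log|z|\,H_\alpha))$ for $z\neq0$. There is a symbol $\Theta_0$ on $\Omega\times\Omega$ with $\|\Theta_0\|_p\leq1$ such that, where $\sigma\neq0$,
\[
 |\Theta_0-f\circ\sigma|\leq Ce^{-\delta(\lambda)/2}(1+|\sigma|^{-1}).
\]
\end{lem}

\begin{proof}
In a simply laced root system, exactly $4\cox-6$ roots are not orthogonal to $\alpha$ \cite[Ch.~VI, \S1.11]{B}. So there are $2d$ roots $\beta$ with $\beta(H_\alpha)=-1$. The involution $\beta\mapsto-\alpha-\beta=-s_\alpha\beta$ preserves this set. It exchanges positive and negative roots, because $\alpha$ is simple. Let $\beta_1,\dots,\beta_d$ be the positive ones.

Let $Z\in\mathfrak g_{-\alpha}$ be the image of $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Choose $X_l\in\mathfrak g_{\beta_l}$ and $Y_l\in\mathfrak g_{-\alpha-\beta_l}$ with $[X_l,Y_l]=Z$. All other brackets among these vectors and $Z$ vanish, since $-\alpha$ is the only root taking a value at most $-2$ on $H_\alpha$. Write $X=\sum x_lX_l$, $Y=\sum y_lY_l$ and $w_\alpha=\iota_\alpha\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and put
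\[
 U(x,s)=w_\alpha\exp(X+sZ),\qquad V(y,t)=\exp(Y+tZ).
\]
The Heisenberg relations give
\[
 U(x,s)V(y,t)=\exp(\Ad(w_\alpha)Y)\;w_\alpha\exp(\sigma Z)\;\exp(X).
\]
Here $\Ad(w_\alpha)Y\in\bigoplus_l\mathfrak g_{-\beta_l}$. For $\sigma\neq0$, the middle factor is the image under $\iota_\alpha$ of
\[
 \begin{pmatrix}\sigma&1\\-1&0\end{pmatrix}=\begin{pmatrix}1&0\\-\sigma^{-1}&1\end{pmatrix}\begin{pmatrix}\sigma&0\\0&\sigma^{-1}\end{pmatrix}\begin{pmatrix}1&\sigma^{-1}\\0&1\end{pmatrix}.
\]
Let $g_\lambda=\exp(\lambda/2)$ and $\Theta_0=\varphi(g_\lambda U(x,s)V(y,t)g_\lambda)$. Then $\|\Theta_0\|_p\leq\|\check\varphi\|_p\leq1$.

Move the left copy of $g_\lambda$ past the two factors belonging to negative roots, and the right copy past the two factors belonging to positive roots. Each of these four factors becomes the exponential of a vector of norm at most $Ce^{-\delta(\lambda)/2}(1+|\sigma|^{-1})$. What remains in the middle is $\iota_\alpha(\pm1)\exp(\lambda+\log|\sigma|\,H_\alpha)$, and $\iota_\alpha(\pm1)\in K$. The estimate follows from \eqref{eq:lip}.
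\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:move}]
Let $\frac54k\leq a\leq b\leq\frac74k$ and $\delta(\lambda)\geq4(A+3)k$. Take $f$ and $\Theta_0$ from Lemma \ref{lem:heis}, and put $f(0)=0$. Both are bounded by $1$, so
\[
 |\Theta_0-f\circ\sigma|\leq Ce^{-\delta(\lambda)/4}(1+|\sigma|^{-1/2}).
\]
Formula \eqref{eq:fab} expresses $f_{a,b}\circ\sigma$ as an integral of symbols obtained from $f\circ\sigma$ by the substitutions used for \eqref{eq:affine}. Let $\Theta$ be the same integral formed with $\Theta_0$. Then $\|\Theta\|_p\leq C$. The function $\rho_b-\rho_a$ is supported in $[0,1]$ and bounded by $Ce^{2k}$, and $|z|^{-1/2}$ is locally integrable. Hence, for large $k$,
\[
 |\Theta-f_{a,b}\circ\sigma|\leq Ce^{2k}e^{-\delta(\lambda)/4}\leq e^{-Ak}.
\]
Lemma \ref{lem:step} gives a function $h$ with $\|h\|_{p,d}\leq C$ that equals $f_{a,b}(0)$ for $|z|\leq e^{-2k}$ and vanishes for $|z|\geq e^{-k}$. By the definition of $N(k)$, we have $|f_{a,b}(0)|\leq C/N(k)$. By \eqref{eq:fab0}, this reads
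\[
 \Big|\int\Big(\varphi\big(\exp(\lambda+(r-b)H_\alpha)\big)-\varphi\big(\exp(\lambda+(r-a)H_\alpha)\big)\Big)\,d\kappa(r)\Big|\leq\frac C{N(k)}.
\]
Take $b=\frac74k$, $a=b-t$ and $\lambda=\mu+bH_\alpha+\sum_{\alpha'\neq\alpha}t_{\alpha'}H_{\alpha'}$ with $t_{\alpha'}\in[-2,0]$. These $\lambda$ are admissible if $C_1$ is large enough. Integrating each $t_{\alpha'}$ against $\kappa$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
Let $H\in\mathfrak a$ satisfy $\alpha(H)=1$ for all simple roots. It is a positive combination of the $H_\alpha$. So, for any $R>0$, we can go from $RkH$ to $2RkH$ by steps $tH_\alpha$ with $0\leq t\leq k/2$, staying within distance $Ck$ of the segment between these points. Here $C$ is independent of $R$ and $k$, and the number of steps is independent of $k$. Fix $R$ so large that $\delta\geq C_1k$ along the path. Proposition \ref{prp:move} gives
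\[
 |\Phi(2RkH)-\Phi(RkH)|\leq C/N(k)\qquad(k\geq k_0).
\]
Since $\Phi$ vanishes at infinity, we get, for all $\varphi_0\in C_0(G)$ and all $i$ with $2^i\geq k_0$,
\[
 |\Phi(R2^iH)|\leq C\|\check\varphi_0\|_p\sum_{j\geq i}\frac1{N(2^j)}.
\]
Let $\varphi_0$ run through a net as in the definition of the $\ap{p}$. For fixed $i$, the left-hand side tends to $1$. So the tails of the series are bounded below, and the series diverges.
\end{proof}

The two implications combine to give the main theorem.

\begin{thm}\label{thm:main}
For every $n\geq 3$,
\[
p(\SL(n,\R))=\sup\{p\geq2:(W_{p,n-2})\text{ holds}\}.
\]
For $G$ as in Theorem \ref{thm:nec}, we have $p(G)\leq p(\SL(\cox,\R))$. If $\Gamma$ is a lattice in $G$ and $(W_{p,\cox-2})$ fails, then $L^p(L(\Gamma))$ has neither the OAP nor the CBAP.
\end{thm}

\begin{proof}
The Coxeter number of $\SL(n,\R)$ is $n$, so the first two assertions follow from Theorems \ref{thm:suff} and \ref{thm:nec}. The last one follows from Theorem \ref{thm:nec} and Section \ref{sec:ap}.
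\end{proof}

For instance, the group $\SO_0(m,m)$ with $m\geq4$ has Coxeter number $2m-2$ and is a closed subgroup of $\SL(2m,\R)$. Hence
\[
 p(\SL(2m,\R))\leq p(\SO_0(m,m))\leq p(\SL(2m-2,\R)).
\]

\begin{rmk}
Condition $(W_{p,d})$ fails beyond the Bochner--Riesz exponent $2+\frac2d$, by the classical kernel test. Let $f$ be continuous and supported in $[-1,1]$. The kernel of the Fourier multiplier in Remark \ref{rmk:fourier} has $L^{p'}$-norm at most $C\|f\|_{p,d}$. Up to a reflection, it is $\hat f(t)$ times a fixed solution of the free Schr\"odinger equation. That solution has constant $L^2$-norm and is $O((1+|t|)^{-d/2})$. Hence
\[
\big\|(1+|t|)^{d(\frac12-\frac1p)}\hat f\big\|_{L^{p'}}\leq C\|f\|_{p,d}.
\]
For $p>2+\frac2d$, this bounds a H\"older norm of $f$, so $N_{p,d}(k)$ grows exponentially. Thus $p(\SL(n,\R))\leq2+\frac2{n-2}$, with equality if and only if $(W_{p,n-2})$ holds for all $2\leq p<2+\frac2{n-2}$.
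\end{rmk}

\end{document}
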